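# An almost uniformly most powerful omnibus test

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is widely held that no omnibus test is best against all alternatives. We show that, among tests respecting the symmetry of the problem, one test is almost best against all of them. For a Gaussian mean vector, an explicit level-α test matches the power (when at least 1/2) of every permutation-invariant level-α test, at every alternative and in every dimension, using at most $1+C/\sqrt{\log(1/\alpha)}$ times as many observations. The Bayes factor of a single proper prior has essentially the same property. An excess of order $(\log(1/\alpha))^{-2/3}$ is unavoidable. We prove analogous upper bounds for multinomial goodness of fit and for covariance matrices. In particular, we give a polynomial-time constant-competitive uniformity test, where the best known ratio was polylogarithmic.

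## 1. The question and previous results

Consider the lack-of-fit problem

$$Y_i=f_0(x_i)+\sum_{k=1}^K a_kv_k(x_i)+\sigma\varepsilon_i,\qquad i=1,\dots,n.$$

Here $f_0$ lies in a given linear model, $\sigma$ is known, and the errors are independent standard normals. The $v_k$ are orthonormal for the empirical measure of the design and orthogonal to the linear model. The standardized coefficient estimates satisfy

$$X\sim P_\theta=N(\theta,I_K),\qquad \theta=\sqrt n\,a/\sigma,$$

and we test $\theta=0$. Multiplying $\theta$ by $\lambda$ corresponds to multiplying the sample size by $\lambda^2$.

Aerts, Claeskens and Hart [1] proposed rejecting when the posterior probability of the null model is small; see also [2]. Their "singleton" BIC statistic is $\sum_k e^{X_k^2/2}$. For $K=o(n^{1/8})$ and finitely many nonzero coefficients, they showed that it has the same limiting power as $\max_k X_k^2$. They asked which alternative models lead to optimal power, and recorded the consensus that "no single omnibus test is superior for all types of alternatives."

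Some restriction on the competitors is necessary, since no test can compete with all tests aimed at a particular direction [3]. The classical restriction is invariance. For a compact group $G\subset O(K)$, define the power envelope

$$\pi_\alpha(\theta)=\sup\{E_\theta\varphi:\ 0\le\varphi\le1,\ \varphi\text{ is }G\text{-invariant},\ E_0\varphi\le\alpha\}.$$

For the permutation group, this is the power of an oracle that knows all the coefficients but not their positions. The competitors then include the singleton and all-subsets BIC tests, the chi-square and max tests, higher criticism, and every symmetric combination of p-values. These tests differ greatly: each of the chi-square and max tests can need about $\sqrt K/\log K$ times as many observations as the other. We ask whether one test can come close to the entire envelope.

The strongest previous results that I know are the following.

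* **Fixed dimension.** Likelihood ratio tests are efficient as $\alpha\to0$ when the dimension and the alternative are fixed [4, 5]. The example above shows that this is not uniform.
* **Particular classes of alternatives.** Detection boundaries are known and adaptively attainable for sparse mixtures [6, 7, 8]. Minimax rates are known for sparse vectors [9].
* **Particular classes of competitors.** Kock and Preinerstorfer [10] construct a test that is consistent whenever some $p$-norm test is.
* **The invariant oracle.** Weinstein [11] characterizes this oracle for problems that include global testing. He leaves open whether it is uniformly attainable outside Robbins's compound decision problems.
* **Multinomial data.** Building on the competitive framework of [12], Blanc, Canonne and Waingarten [13] give a uniformity test that uses $m\cdot\mathrm{polylog}(m)$ observations whenever the oracle needs $m$. They obtain a polylogarithmic ratio for the sequential problem too.
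* **Covariance matrices.** Asymptotic invariant power envelopes are known for perturbations of fixed rank [14].

## 2. New results

Let $dg$ be Haar probability on $G$. For $0<r<1$, put

$$W_r(x)=(1-r^2)^{-K/2}\int_G\exp\Big(\frac{r\langle x,gx\rangle-r^2|x|^2}{1-r^2}\Big)dg,\qquad M(r)=\int_G\frac{dg}{\det(I-rg)}.$$

For the permutation group, $W_r$ is a permanent:

$$W_r(x)=\frac{e^{-r^2|x|^2/(1-r^2)}}{K!\,(1-r^2)^{K/2}}\ \operatorname{per}\big(e^{rx_ax_b/(1-r^2)}\big)_{a,b\le K}.$$

By Molien's formula, the coefficient of $r^k$ in $M(r)$ is the dimension of the space of homogeneous invariant polynomials of degree $k$. Let $\operatorname{par}(k)$ be the number of partitions of $k$. Call $G$ *of partition type* if

$$M(r)\le\sum_{k\ge0}\operatorname{par}(k)r^k=\prod_{k\ge1}(1-r^k)^{-1}\qquad(0<r<1).$$

The permutation group qualifies, because its invariants are generated by the power sums. So does every compact orthogonal group containing it. Other examples are $O(d)$ acting by conjugation on symmetric matrices and $O(d)\times O(d')$ acting on rectangular matrices. Their invariants are generated by $\operatorname{tr}X^k$ and $\operatorname{tr}(X^TX)^k$, respectively.

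Throughout, $L=\log(1/\alpha)$ and $r_j=e^{-4/j}$. The letter $C$ denotes an absolute constant.

**Theorem 1 (one test for all alternatives).** Let $K\ge1$, let $G$ be of partition type, and let $0<\alpha\le0.05$. Put $j=\lfloor\sqrt L/1.73\rfloor$. The test
$$\psi_\alpha=1\{W_{r_j}\ge M(r_j)/\alpha\}$$
has level at most $\alpha$. For every $\theta$ with $\pi_\alpha(\theta)\ge1/2$ and every $\lambda\ge(1+C/\sqrt L)^{1/2}$,

$$E_{\lambda\theta}\,\psi_\alpha\ \ge\ \pi_\alpha(\theta).\tag{1}$$

At a fixed level, therefore, not knowing the alternative costs only a constant factor in sample size. As $\alpha\to0$, this factor tends to 1 uniformly in the dimension, the alternative and the power.

The theorem also gives minimax adaptation over all invariant classes at once. Suppose any level-α test has power at least $1-\beta\ge1/2$ throughout an invariant set $\Theta$. Its average over $G$ does too, so $\psi_\alpha$ has that power throughout $\lambda\Theta$.

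**Theorem 2 (one prior for all alternatives).** Let $G$ be of partition type. There is a proper prior $\Pi$, depending only on $G$, whose Bayes factor
$$B(x)=\int e^{\langle\theta,x\rangle-|\theta|^2/2}\,\Pi(d\theta)$$
satisfies
$$P_0(B\ge1/\alpha)\le\alpha,\qquad P_{\lambda\theta}(B\ge1/\alpha)\ge\pi_\alpha(\theta)-e^{-\sqrt L}$$
for all $\alpha,\theta,\lambda$ as in Theorem 1. Moreover, if $0<\beta\le1/2$ and $\alpha\le\alpha_0(\beta)$, then $\pi_\alpha(\theta)\ge1-\beta$ implies $P_{\lambda\theta}(B\ge1/\alpha)\ge1-\beta$.

With equal prior odds, this test rejects only when the posterior probability of the null is below $\alpha$. Thus Lindley's paradox, as discussed in [1, §4.3], does not occur. Note that the prior is placed on the standardized effects $\theta$.

**Corollary 3 (universal consistency).** Take a sequence of groups of partition type and invariant tests $\varphi_K$ with $\limsup E_0\varphi_K<1$ and $E_{\theta_K}\varphi_K\to1$. For every $\epsilon>0$, the Bayes factors of Theorem 2 tend to infinity in probability under $(1+\epsilon)\theta_K$.

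**Theorem 4 (some excess is necessary).** For all sufficiently small $\alpha$, there is a $K$ with the following property. If $G$ is the group of permutations or of signed permutations, no level-α test satisfies (1) at all $\theta$ with $\pi_\alpha(\theta)\ge1/2$ when $\lambda^2=1+L^{-2/3}/11$.

The method extends beyond normal means. Consider i.i.d. observations in one of these problems.

* **(a) Uniformity.** The distribution on $\{1,\dots,K\}$ is arbitrary and the null is uniform. The group $G$ relabels the cells.
* **(b) Identity covariance.** The distribution is $N_K(0,\Sigma)$ with $\Sigma$ positive definite, and the null is $\Sigma=I$. Here $G=O(K)$.
* **(c) Sphericity.** The model is as in (b), and the null is $\Sigma\propto I$. The group also contains common rescalings of the observations.

**Theorem 5.** Let $K,m\ge1$ and $\alpha,\beta\in(0,1/8]$, and put $\ell=\log(1/\max(\alpha,\beta))$. In each of (a)–(c), there is a level-α test using at most
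$$(1+C/\sqrt\ell)\,m+C$$
observations with the following property. Its power is at least $1-\beta$ at every distribution at which some invariant level-α test on $m$ observations has power at least $1-\beta$.

In (a), the test runs in randomized time polynomial in $K$, $m$ and $\log(1/(\alpha\beta))$.

Following [13], let $\mathrm{opt}(P)$ be the number of observations needed to distinguish the uniform distribution from all relabelings of $P$, with both errors at most $1/10$. A *tracker* is a sequential test whose probability of ever rejecting the uniform distribution is at most $\delta$.

**Corollary 6.** Fix $\delta\in(0,1/4]$. There is a tracker whose expected stopping time at every nonuniform $P$ is
$$O\big(\mathrm{opt}(P)\,\log\log(\mathrm{opt}(P)+16)\big),$$
uniformly in $K$. The iterated logarithm cannot be replaced by a function of smaller order, even for $K=2$.

**The idea.** Discarding a small fraction of the data smooths any test. On invariant functions, this smoothing has a Hilbert–Schmidt norm bounded independently of the dimension. By Cauchy–Schwarz, a single statistic is then large whenever any smoothed invariant test of small level is large. The cost is a factor in the level, which a little more data repays.

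Partition counts appear in [12], through a union bound over sample profiles. Permanents appear in the study of permutation mixtures [15]. Here partitions count the invariants of each degree, which is why the bound depends on neither the dimension nor the sample size.

## 3. Proof of Theorem 1

Write $p_\theta$ for the density of $P_\theta$. Norms are taken with respect to $P_0$. For $0<\rho<1$, the Ornstein–Uhlenbeck operator is

$$T_\rho f(x)=Ef\big(\rho x+\sqrt{1-\rho^2}Z\big)=\int k_\rho(x,y)f(y)\,P_0(dy),$$

where $Z\sim P_0$ and

$$k_\rho(x,y)=(1-\rho^2)^{-K/2}\exp\frac{2\rho\langle x,y\rangle-\rho^2(|x|^2+|y|^2)}{2(1-\rho^2)}.$$

It preserves invariance, and it satisfies $T_\rho T_{\rho'}=T_{\rho\rho'}$ and $E_\theta T_\rho f=E_{\rho\theta}f$. Nelson's inequality [16] states that $\|T_\rho f\|_2\le\|f\|_{1+\rho^2}$.

We also use the bound, valid for $u>0$,

$$\log\prod_{k\ge1}(1-e^{-ku})^{-1}\le\frac1u\int_0^\infty-\log(1-e^{-y})\,dy=\frac{\pi^2}{6u}.\tag{2}$$

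**Lemma 7.** For any compact $G\subset O(K)$:

1. $E_0W_r=M(r)$, and the density $W_rp_0/M(r)$ has second moment at most $2K/(1-r)$.
2. Every invariant $f\in L^2(P_0)$ satisfies $(T_{\sqrt r}f(x))^2\le W_r(x)\|f\|_2^2$ for all $x$.

*Proof.* We have $W_r(x)=\int_G k_r(x,gx)\,dg$, and

$$k_r(x,gx)\,p_0(x)=(2\pi(1-r^2))^{-K/2}\exp\Big(-\frac{|(g-rI)x|^2}{2(1-r^2)}\Big).$$

This is $1/\det(I-rg)$ times a centered Gaussian density. The singular values of $g-rI$ are at least $1-r$, so that Gaussian has covariance at most $\frac{1+r}{1-r}I$. Integrating over $g$ proves part 1.

For part 2, put $\bar k(x,y)=\int_Gk_{\sqrt r}(gx,y)\,dg$. Invariance gives $T_{\sqrt r}f(x)=\int\bar k(x,y)f(y)\,P_0(dy)$. By symmetry of the kernel and the semigroup property,

$$\|\bar k(x,\cdot)\|_2^2=\iint k_r(gx,g'x)\,dg\,dg'=W_r(x).$$

Apply Cauchy–Schwarz. ∎

**Lemma 8.** Let $A$ be convex, with $P_0(A)\ge1-\alpha$ and $P_\theta(A)\le\beta$. For $a\ge1$,
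$$P_{a\theta}(A)\le\beta\Big(\frac{\beta}{1-\alpha}\Big)^{a-1}.$$

*Proof.* Marginals of log-concave functions are log-concave (Prékopa's theorem). Hence $h(a)=P_{a\theta}(A)$ is log-concave, and $h(a)\le h(1)^ah(0)^{1-a}$. ∎

**Proposition 9.** Let $G$ be any compact orthogonal group. Suppose $\alpha\le0.05$ and $\pi_\alpha(\theta)\ge1/2$. If $u,v>0$, $0<t<1$ and
$$\lambda\ge e^{(u+v)/2}\Big(1+2\log\frac1{1-t}\Big),$$
then
$$P_{\lambda\theta}\big(W_{e^{-u}}\ge t^2\alpha^{-1-\tanh(v/2)}\big)\ge\pi_\alpha(\theta).$$

*Proof.* An invariant test $\varphi$ has power $E_0[\varphi\Lambda]$ at $\theta$, where
$$\Lambda(x)=\int_G e^{\langle g\theta,x\rangle-|\theta|^2/2}dg.$$
This function is invariant, convex and analytic. It is nonconstant because $\theta\ne0$, so its level sets have measure zero. By the Neyman–Pearson lemma, the envelope is attained by $\varphi=1-1_A$, where $A=\{\Lambda\le c\}$ is convex and $P_0(A)=1-\alpha$.

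Put $\beta=1-\pi_\alpha(\theta)$ and $a=\lambda e^{-(u+v)/2}$. Since $\beta/(1-\alpha)\le e^{-1/2}$, Lemma 8 gives
$$P_{a\theta}(A)\le\beta e^{-(a-1)/2}\le\beta(1-t).$$

Let $f=T_{e^{-u/2}}T_{e^{-v/2}}\varphi$. Then $0\le f\le1$ and $E_{\lambda\theta}(1-f)=P_{a\theta}(A)$. Markov's inequality gives $P_{\lambda\theta}(f<t)\le\beta$.

By Lemma 7 and Nelson's inequality,

$$f^2\le W_{e^{-u}}\,\|T_{e^{-v/2}}\varphi\|_2^2\le W_{e^{-u}}\,\alpha^{2/(1+e^{-v})}.$$

Since $2/(1+e^{-v})=1+\tanh(v/2)$, the claimed event contains $\{f\ge t\}$. ∎

**Proof of Theorem 1.** The level follows from Lemma 7 and Markov's inequality. Since $\sqrt L\ge\sqrt{\log20}>1.73$, we have $j\ge1$ and may choose

$$u=4/j,\qquad \tanh(v/2)=1.7/\sqrt L,\qquad t=e^{-\sqrt L/50}.$$

Each of $u$, $v$ and $\log\frac1{1-t}$ is $O(L^{-1/2})$, uniformly over $L\ge\log20$. So Proposition 9 applies whenever $\lambda\ge(1+C/\sqrt L)^{1/2}$, for a suitable $C$. Its threshold equals $e^{1.66\sqrt L}/\alpha$. By (2),

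$$2^jM(r_j)\le e^{(\log2+\pi^2/24)j}\le e^{0.65\sqrt L}.$$

Therefore

$$P_{\lambda\theta}\Big(2^{-j}\,\frac{W_{r_j}}{M(r_j)}\ge\frac{e^{\sqrt L}}\alpha\Big)\ge\pi_\alpha(\theta).\tag{3}$$

This implies (1). ∎

## 4. The Bayes factor

**Proof of Theorem 2.** Define

$$V=\sum_{j\ge1}2^{-j}\,\frac{W_{r_j}}{M(r_j)},\qquad q=Vp_0.$$

By Lemma 7, $q$ is a probability density with finite second moment. We choose the prior whose marginal density $p_\Pi=\int p_\theta\,\Pi(d\theta)$ maximizes

$$F(\Pi)=\int q\log p_\Pi.$$

This is the reverse information projection of Li and Barron [17]. In [18] it is used to project onto mixtures of null distributions. We project onto mixtures of alternatives.

*Existence.* Sub-probability measures on $\mathbb R^K$ form a vaguely compact metrizable space. For each $x$, the map $\Pi\mapsto p_\Pi(x)$ is vaguely continuous, and $\log p_\Pi\le0$. Fatou's lemma shows that $F$ is upper semicontinuous. Also $F(\delta_0)>-\infty$. So a maximizer exists and has finite value. Its mass is one, since normalizing would otherwise increase $F$.

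*Domination.* Fix $\theta$ and compare $\Pi$ with $(1-s)\Pi+s\delta_\theta$:

$$0\ge\int q\cdot\frac1s\log\Big(1+s\Big(\frac{p_\theta}{p_\Pi}-1\Big)\Big).$$

For $s\le1/2$, the factor multiplying $q$ is at least $-2$. It increases to $p_\theta/p_\Pi-1$ as $s\downarrow0$. Monotone convergence gives $\int qp_\theta/p_\Pi\le1$. Since $B=p_\Pi/p_0$, this says

$$E_\theta[V/B]\le1\qquad\text{for every }\theta.$$

Hence $P_{\lambda\theta}(V>e^{\sqrt L}B)\le e^{-\sqrt L}$. Together with (3), this proves the power bound. The level follows from $E_0B=1$.

*Fixed power.* The set $\{B<1/\alpha\}$ is convex. Suppose $\pi_\alpha(\theta)\ge1-\beta$, so that this set has probability at most $\beta+e^{-\sqrt L}$ at $\lambda\theta$. For small $\alpha$ and $a\ge1+L^{-1/2}$, Lemma 8 bounds its probability at $a\lambda\theta$ by

$$(\beta+e^{-\sqrt L})(2/3)^{1/\sqrt L}.$$

This is at most $\beta$ once $\alpha\le\alpha_0(\beta)$. Enlarging $C$ absorbs the factor $1+L^{-1/2}$. ∎

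**Proof of Corollary 3.** Put $\rho=(1+\epsilon)^{-1/2}$, and define $s\in(0,1)$ by $\rho^2=(1-s)/(1+s)$. Borell's reverse hypercontractive inequality [19] states that $\|T_\rho f\|_{-s}\ge\|f\|_s$ for $f\ge0$.

Apply it to $f=1-\varphi_K$. Since $f^s\ge f$, we get $E_0(T_\rho f)^{-s}\le1/E_0f$, which is bounded for large $K$.

Let $\beta_K=E_{\theta_K}f\to0$. By Markov's inequality, the invariant test $1\{T_\rho f\le\sqrt{\beta_K}\}$ has level $O(\beta_K^{s/2})$, and its type II error at $\theta_K/\rho$ is at most $\sqrt{\beta_K}$. Thus $\pi_{\alpha_K}(\theta_K/\rho)\to1$ for some $\alpha_K\to0$. Theorem 2 with $\lambda=1/\rho$ gives
$$P_{(1+\epsilon)\theta_K}(B\ge1/\alpha_K)\to1.\qquad∎$$

## 5. Proof of Theorem 4

Take $K=\lfloor L^{1/3}/5\rfloor$ and $\mu_0^2=2L+2K\log(2K)$. Both groups have at most $(2K)^K$ elements.

If $|\theta|=\mu_0$, the invariant test $1\{\max_g\langle g\theta,X\rangle\ge\mu_0^2\}$ has level at most $|G|e^{-\mu_0^2/2}\le\alpha$. Its power at $\theta$ is at least $1/2$. So $\pi_\alpha\ge1/2$ on this entire sphere.

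Suppose a level-α test satisfies (1) with the stated $\lambda$. It then has power at least $1/2$ on the sphere of radius $\mu=\lambda\mu_0$. Since $K/\mu_0^2\sim L^{-2/3}/10$, we have $\mu^2\le\mu_0^2+K$ for large $L$.

Apply the Neyman–Pearson lemma to the uniform mixture over that sphere. It follows that the level-α chi-square test $1\{|X|^2>c\}$ has power at least $1/2$ at radius $\mu$. We show that this is false.

First we bound $c$ from below. For $s=\mu_0^2+3K$ and large $L$,

$$P(\chi_K^2>s)\ge\frac{e^{-s/2}(s/2)^{K/2-1}}{\Gamma(K/2)}\ge\frac\alpha L\Big(\frac L{4e^3K^3}\Big)^{K/2}>\alpha.$$

Here we used $s/2\ge L$, $\Gamma(K/2)\le K^{K/2}$ and $L/K^3\ge125>4e^3$. Therefore $c\ge s\ge\mu^2+2K$.

Next, for a scalar standard normal $Z$, uniformly in $y\in\mathbb R$ and $\mu\ge2$,

$$P\big((\mu+Z)^2\le\mu^2+y\big)=\frac12+\frac y{2\mu\sqrt{2\pi}}+O\Big(\frac{1+y^2}{\mu^2}\Big).$$

This follows from Taylor's theorem when $|y|\le\mu$ and is trivial otherwise. Take $y=2K-\chi_{K-1}^2$, independent of $Z$, and average. At radius $\mu$ we obtain

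$$P(|X|^2\le\mu^2+2K)=\frac12+\frac{K+1}{2\mu\sqrt{2\pi}}+O(K^2/\mu^2).$$

Since $K/\mu\to0$, this exceeds $1/2$ for large $L$. The chi-square test therefore has power below $1/2$, a contradiction. ∎

## 6. Proof of Theorem 5

### 6.1 Subsampling

Now $P_0$ denotes the uniform distribution in (a) and $N(0,I_K)$ in (b) and (c).

Let $\Gamma_n$ be the group permuting the $n$ observations in (a). In (b) and (c), let it be $O(n)$ acting on the rows of the data matrix. It commutes with $G$ and preserves the law of the sample under every distribution $P$ in the model.

Let $\mathcal H_n\subset L^2(P_0^n)$ be the space of functions invariant under both $G$ and $\Gamma_n$. By averaging over $\Gamma_m$, we may assume that a competing test lies in $\mathcal H_m$. For $m\le n$, define

$$R_{m,n}\varphi(x)=\int_{\Gamma_n}\varphi\big((\gamma x)_1,\dots,(\gamma x)_m\big)\,d\gamma.$$

This is a contraction from $\mathcal H_m$ to $\mathcal H_n$ that preserves expectations under every $P$. Also $R_{m,n}=R_{j,n}R_{m,j}$ for $m\le j\le n$.

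The following standard type of tail bound replaces hypercontractivity.

**Lemma 10.** If $\varphi\in\mathcal H_m$, $0\le\varphi\le1$ and $E_P\varphi\le a$ with $0<a<1$, then
$$P(R_{m,n}\varphi\ge t)\le(2a^t)^{n/m}.$$

*Proof.* We use Finner's inequality [20]. Let $h_A\ge0$ depend only on the independent variables $(X_i)_{i\in A}$, and suppose each index lies in exactly $N$ of the sets $A$. Then $E\prod_Ah_A\le\prod_A(Eh_A^N)^{1/N}$.

Take all $m$-subsets, so that $N=\binom{n-1}{m-1}$, and put $h_A=a^{-\varphi(X_A)/N}$. Convexity gives $E_Pa^{-\varphi}\le2$. If $U$ is the average of the $\varphi(X_A)$, we obtain
$$E_Pa^{-(n/m)U}\le2^{n/m}.$$
The function $R_{m,n}\varphi$ is the $\Gamma_n$-average of $U$, so by Jensen's inequality it satisfies the same bound. Apply Markov's inequality. ∎

For an orthonormal basis $(e_i)$ of $\mathcal H_m$, define the invariant statistic

$$W_{m,n}=\sum_i(R_{m,n}e_i)^2.$$

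Expanding $\varphi\in\mathcal H_m$ in this basis and applying Cauchy–Schwarz gives

$$(R_{m,n}\varphi)^2\le W_{m,n}\,E_0\varphi^2.\tag{4}$$

This holds almost surely under $P_0$. It therefore holds almost surely under every $P$ in the model, since $P\ll P_0$.

### 6.2 The dimension-free bound

**Lemma 11.** Put $D=n-m$. In (a), $\log E_0W_{m,n}\le\pi^2n/(6D)$ for $D\ge1$. In (b) and (c), $\log E_0W_{m,n}\le3n/D$ for $D\ge4$.

*Proof.* Write $R=R_{m,n}$. Then $E_0W_{m,n}=\operatorname{tr}R^*R$.

**(a)** The Hoeffding decomposition splits $\mathcal H_m$ orthogonally into spaces of functions $\sum_{|A|=k}h(X_A)$, for $0\le k\le m$. Here $h$ is symmetric, invariant under relabeling, and has mean zero in each argument.

Such an $h$ depends only on the multiset of multiplicities among its $k$ arguments. So the $k$th space has dimension at most $\operatorname{par}(k)$.

The operator $R$ sends the sum over $k$-subsets of $\{1,\dots,m\}$ to $\binom mk/\binom nk$ times the sum over $k$-subsets of $\{1,\dots,n\}$. Distinct summands are orthogonal. Hence $R$ multiplies squared norms by $\binom mk/\binom nk\le(m/n)^k$, and

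$$\operatorname{tr}R^*R\le\sum_k\operatorname{par}(k)(m/n)^k.$$

Now use (2) and $\log(n/m)\ge D/n$.

**(b)** The adjoint $R^*$ is conditional expectation given the first $m$ rows. The transform $f\mapsto Ef(\,\cdot+Z)$, with $Z$ a standard Gaussian matrix, is a bijection on polynomials that commutes with orthogonal maps. After this transform, $R$ is given by the same formula as before, while $R^*$ sets the last $n-m$ rows to zero.

The $O(m)\times O(K)$-invariant polynomials in an $m\times K$ matrix $Y$ are dense in $\mathcal H_m$. They have as a basis the zonal polynomials $C_\kappa(Y^TY)$, where $\kappa$ ranges over partitions with at most $\min(m,K)$ parts. We use two classical identities [21, Chapter 7]:

$$\int_{O(n)}C_\kappa(AOA'O^T)\,dO=\frac{C_\kappa(A)C_\kappa(A')}{C_\kappa(I_n)},\qquad C_\kappa(I_n)=c_\kappa\prod_i\prod_{j=0}^{\kappa_i-1}(n-i+1+2j).$$

Here $A,A'$ are positive semidefinite, and $c_\kappa>0$ does not depend on $n$.

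Take $A=\operatorname{diag}(I_m,0)$, and $A'=YY^T$ for an $n\times K$ matrix $Y$. Then $R$ multiplies $C_\kappa$ by $C_\kappa(I_m)/C_\kappa(I_n)$, and $R^*$ maps $C_\kappa$ to $C_\kappa$. So the complete list of eigenvalues of $R^*R$ is

$$\prod_i\prod_{j=0}^{\kappa_i-1}\frac{m-i+1+2j}{n-i+1+2j}\ \le\ \prod_iw_{\kappa_i},\qquad w_k=\prod_{j=0}^{k-1}\frac{m+2j}{n+2j}.$$

Summing over all partitions gives $\operatorname{tr}R^*R\le\prod_{k\ge1}(1-w_k)^{-1}$.

Put $b=2m/D+1/2$. Since $D\ge4$,

$$1+\frac D{m+2j}\ge1+\frac2{b+j-1/2}\ge\Big(1+\frac1{b+j}\Big)^2.$$

Thus $w_k\le(1+k/b)^{-2}$, and

$$\log\operatorname{tr}R^*R\le b\int_1^\infty-\log(1-y^{-2})\,dy=2b\log2\le3n/D.$$

**(c)** The space $\mathcal H_m$ is a closed subspace of the space in (b). Restricting $R$ cannot increase its Hilbert–Schmidt norm. ∎

### 6.3 A computable statistic for uniformity

**Lemma 12.** In (a), there is a statistic $\widetilde W\ge W_{m,n}$ with $E_0\widetilde W\le e^{17n/D}$. It is an explicit multiple of the permanent of a positive $K\times K$ matrix computable in polynomial time.

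*Proof.* Let $x$ be the vector of cell counts. A random subsample of size $j$ has counts $y$ with probability
$$H(x,y)=\prod_a\binom{x_a}{y_a}\Big/\binom nj.$$
The null probability of $y$ is $Q(y)=j!\,K^{-j}/\prod_ay_a!$.

By Parseval's identity, $W_{j,n}(x)$ is the squared norm of the projection of $H(x,\cdot)/Q$ onto the invariant functions. That is,

$$W_{j,n}(x)=\frac1{K!}\sum_{g\in G}\sum_y\frac{H(x,y)H(gx,y)}{Q(y)}.$$

Expanding the permanent therefore gives, for $z>0$,

$$\frac1{K!}\operatorname{per}\Big(\sum_{i\ge0}\binom{x_a}i\binom{x_b}i\,i!\,(Kz)^i\Big)_{a,b}=\sum_{j=0}^nz^jj!\binom nj^2W_{j,n}(x).$$

Choose $z=4(m+1)/D^2$. Let $c_j$ be the coefficients on the right, normalized to sum to one, and put $\widetilde W=\frac43\sum_jc_jW_{j,n}$. Note that

$$\frac{c_{j+1}}{c_j}=\frac{z(n-j)^2}{j+1}.$$

This ratio is at least 4 for $j\le m$, so $\sum_{j\ge m}c_j\ge3/4$. Also, $W_{j,n}(x)$ is the squared norm of the functional $\varphi\mapsto R_{j,n}\varphi(x)$. The factorization $R_{m,n}=R_{j,n}R_{m,j}$ then gives $W_{j,n}\ge W_{m,n}$ for $j\ge m$. Hence $\widetilde W\ge W_{m,n}$.

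For $j\le n-D/8$, Lemma 11 gives $E_0W_{j,n}\le e^{14n/D}$. (For $j=0$, note that $W_{0,n}=1$.)

For $j\ge n-D/4$, the coefficient ratio is at most $1/4$. Consequently
$$\sum_{j>n-D/8}c_j\le\tfrac43\,4^{1-D/8}\le6e^{-D/6}.$$
For these indices we use $E_0W_{j,n}\le\dim\mathcal H_j\le\operatorname{par}(n)\le e^{3\sqrt n}$, where the last bound follows from (2) with $u=n^{-1/2}$.

Since $3\sqrt n-D/6\le14n/D$, we conclude that
$$E_0\widetilde W\le\tfrac43\cdot7e^{14n/D}\le e^{17n/D}.\qquad∎$$

### 6.4 The test

First assume $\ell\ge100$. Put $\epsilon=10/\sqrt\ell\le1$ and $\tau=\epsilon/4$. Define

$$n_0=m,\qquad n_i=\lceil(1+\epsilon)n_{i-1}\rceil+3\quad(i=1,2,3).$$

Then $n_3\le(1+7\epsilon)m+28$, $n_3-n_2\ge4$ and $n_3/(n_3-n_2)\le2/\epsilon$.

Let $S=W_{n_2,n_3}$ in (b) and (c), and let $S$ be the corresponding $\widetilde W$ in (a). Lemmas 11 and 12 give $E_0S\le M_*:=e^{34/\epsilon}$. In (c), $S$ is scale invariant, so this holds throughout the null.

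**The test rejects when $S\ge4M_*/\alpha$.** We prove the stronger bounds

$$P_0(S\ge2M_*/\alpha)\le\alpha/2,\qquad P(S<8M_*/\alpha)\le\beta/2,\tag{5}$$

for every $P$ at which some level-α test $\varphi\in\mathcal H_m$ has type II error at most $\beta$. The first bound is Markov's inequality.

For the second, define two auxiliary tests, used only in the analysis:

$$\varphi_1=1\{R_{n_0,n_1}\varphi>\tau\},\qquad\varphi_2=1\{R_{n_1,n_2}\varphi_1\ge1-\tau\}.$$

Let $\alpha_i$ be the level of $\varphi_i$ and $\beta_i$ its type II error at $P$. Note that $(1-\tau)(1+\epsilon)\ge1+\epsilon/2$. Markov's inequality, and Lemma 10 applied to $1-\varphi$, give

$$\alpha_1\le\alpha/\tau,\qquad\beta_1\le4\beta^{1+\epsilon/2}.$$

Using the same two inequalities with their roles exchanged gives

$$\alpha_2\le4(\alpha/\tau)^{1+\epsilon/2},\qquad\beta_2\le\beta_1/\tau.$$

Since $\epsilon\ell/2=50/\epsilon$, it follows that

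$$\max(\alpha_2/\alpha,\ \beta_2/\beta)\le64\epsilon^{-2}e^{-50/\epsilon}\le e^{-40/\epsilon}.$$

The event $\{R_{n_2,n_3}\varphi_2\ge1/2\}$ has $P$-probability at least $1-2\beta_2\ge1-\beta/2$. On this event, (4) gives
$$S\ge\frac{e^{40/\epsilon}}{4\alpha}\ge\frac{8M_*}{\alpha}.$$
This proves (5).

If $\ell<100$, replace the competitor by $1\{R_{m,300m}\varphi\ge1/2\}$. We have $2\sqrt a\le a^{1/6}$ for $a\le1/8$, so Lemma 10 bounds its errors by $\alpha^{50}$ and $\beta^{50}$. Since $50\log8>100$, the previous case applies. It uses at most $2400m+28$ observations, which is within the claimed bound for a suitable $C$.

It remains to compute the test in (a). Jerrum, Sinclair and Vigoda [22] approximate the permanent of a nonnegative matrix within a factor 2, with failure probability $\eta$, in time polynomial in the input size and $\log(1/\eta)$. Use this approximation for $S$, with $\eta=\min(\alpha,\beta)/2$. By (5), the errors remain at most $\alpha$ and $\beta$. ∎

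## 7. Proof of Corollary 6

**Upper bound.** We use doubling, as in [13]. At stage $s\ge1$, take the test of Theorem 5 with $m=2^s$ and $\alpha=\beta=1/10$. Run it on $O(\log(2s/\delta))$ fresh samples, and stop if a majority of the runs reject. The number of runs is chosen to make the majority's errors at most $\delta/(2s^2)$. The total level is then below $\delta$.

Averaging over relabelings makes the oracle defining $\mathrm{opt}(P)$ invariant. Let $s_0$ be the first stage with $2^{s_0}\ge\mathrm{opt}(P)$. Every stage from $s_0$ onward stops with probability at least $7/8$. Stage $s$ costs $O(2^s\log(2s/\delta))$ observations, so the expected total is $O(2^{s_0}\log(2s_0/\delta))$.

**Lower bound.** This is essentially Farrell's theorem [23]; here is a short proof. Take $K=2$ and $P_s=(\frac12+\eta_s,\frac12-\eta_s)$ with $\eta_s=e^{-s^2}$. Then $\mathrm{opt}(P_s)\asymp\eta_s^{-2}$.

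Let $N$ be a tracker's stopping time, and put $n_s=\lceil4E_sN+\eta_s^{-2}\rceil$. A competitive ratio of smaller order would give $n_s\eta_s^2=o(\log s)$, and hence $n_{s-1}\eta_s^2\to0$. In particular, the events $A_s=\{n_{s-1}<N\le n_s\}$ are eventually disjoint.

Pinsker's inequality gives $P_s(N\le n_{s-1})\le1/4+o(1)$, and Markov's inequality gives $P_s(N>n_s)\le1/4$. So $P_s(A_s)\ge1/3$ for large $s$. Data processing for relative entropy now yields

$$\tfrac13\log\frac1{P_0(A_s)}\le4n_s\eta_s^2+\log2=o(\log s).$$

Thus $\sum_sP_0(A_s)=\infty$, which is impossible for disjoint events. ∎

## 8. Scope and remaining questions

**Ordered coefficients.** Tests that favor low frequencies, such as the nested tests of [1], are not permutation invariant, so Theorem 1 does not dominate them. An ordering can be built into the prior. Let $B_K$ be the Bayes factor for the first $K$ coefficients, and take positive weights $\omega_K$ summing to one. The test $\sum_K\omega_KB_K\ge1/\alpha$ has level $\alpha$. For every $K$ simultaneously, it inherits Theorem 2 against the oracle of level $\alpha\omega_K$.

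**Unknown variance.** Suppose $\sigma^2$ is replaced by an independent chi-square estimate on $\nu$ degrees of freedom. Given $s=\sigma/\hat\sigma$, the coefficient vector is $N(s\theta,s^2I)$, which is within total variation $O(\sqrt K\,|s-1|)$ of $P_{s\theta}$. So for fixed $\alpha$ and $K/\nu\to0$, Theorems 1 and 2 hold with a larger $C$ and additive errors $o(1)$.

**What is not settled.** The constants in the proofs are large, and I make no claim about numerical performance at $\alpha=0.05$. The prior of Theorem 2 solves a concave maximization problem but has no known closed form. Finally, Theorems 1 and 4 place the optimal excess sample size between orders $L^{-2/3}$ and $L^{-1/2}$. The limiting efficiency is exactly one, but this second-order exponent remains open.
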